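\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\A{{\mathcal A}}
\def\T{{\mathcal T}}
\def\RR{{\mathfrak R}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\M{{\mathbb M}}
\def\Aut{{\mathrm{Aut}}}
\def\Out{{\mathrm{Out}}}
\def\Hom{{\mathrm{Hom}}}
\def\Mod{{\mathrm{Mod}}}
\def\Rep{{\mathrm{Rep}}}
\def\Vect{{\mathrm{Vec}}}
\def\Sym{{\mathrm{Sym}}}
\def\Alt{{\mathrm{Alt}}}
\def\Lie{{\mathrm{Lie}}}
\def\Nor{{\mathrm N}}
\def\Cen{{\mathrm C}}
\def\orb{/\!\!/}

\title{On the automorphism groups of holomorphic conformal nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
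\maketitle

\begin{abstract}
We show that every compact Lie group is the full automorphism group of a holomorphic conformal net, and of a unitary holomorphic vertex operator algebra. For a finite group the anomaly, and hence the tensor category of all twisted solitons, can be prescribed as well. In particular there are holomorphic nets without any symmetry, and no chain of cyclic or solvable orbifold constructions connects them to a lattice net.
\end{abstract}

\section{Introduction}

Let $\A$ be a completely rational conformal net. Each finite group $N$ of automorphisms of $\A$ gives a completely rational orbifold net $\A^N$ (cf.\ \cite{X1}), whose representations come from twisted solitons of $\A$. For the outer automorphism of $SU(n)_k$ these solitons were constructed in \cite{X2}, and their general structure is now well understood, both for nets and for vertex operator algebras (cf.\ \cite{Mu,Mc,Ri}). The simplest case is that of a \emph{holomorphic} net, one whose only irreducible representation is the vacuum. Then there is one irreducible $g$-twisted soliton for each $g\in N$, and these solitons form a pointed fusion category $\Vect_N^\omega$. The class $\omega\in H^3(N,\C^\times)$ is called the anomaly. When it vanishes, twisted representations can be adjoined to $\A^N$ to give another holomorphic net.

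This theory takes the symmetry as given. We ask which symmetry a net can have: which groups occur as the \emph{full} automorphism group, and must a holomorphic net have any automorphism at all? The familiar examples are highly symmetric. Lattice nets carry a torus action, the moonshine net has the Monster, and the known holomorphic theories of central charge $24$ are all linked by cyclic orbifolds (cf.\ \cite{FLM,MS,BLS}). Our main results answer both questions.

\begin{itemize}
\item Every compact Lie group, connected or not, is the full automorphism group of a holomorphic conformal net (Th.~\ref{main}). The automorphism groups of unitary holomorphic vertex operator algebras are exactly the complex reductive algebraic groups (Cor.~\ref{reductive}).
\item For every finite group $G$ and every $\omega\in H^3(G,\C^\times)$ there is a holomorphic net whose full automorphism group is $G$ and whose anomaly is $\omega$ (Th.~\ref{anomaly}).
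\item There are infinitely many holomorphic nets with trivial automorphism group. None of them can be reached from another holomorphic net by an orbifold with a solvable group (Cor.~\ref{isolated}).
\end{itemize}

The closest earlier result is the theorem of Evans and Gannon \cite{EG} that every finite group acts, with any given anomaly, on some holomorphic net. There the group is obtained as a subgroup of the automorphism group, which is not determined. Dong and Griess \cite{DG} proved that the automorphism group of a finitely generated vertex operator algebra is algebraic; Cor.~\ref{reductive} says which algebraic groups occur in the unitary holomorphic case. As far as we know, no holomorphic theory of positive central charge with trivial automorphism group was known before.

The main difficulty is that an orbifold can acquire new automorphisms which mix twisted and untwisted sectors, as happens for the moonshine module. We prevent this in two steps. First we orbifold a large tensor power by a diagonal action, which makes the twisted sectors too heavy to mix with the generators of the untwisted sector. This introduces unwanted permutations of the factors. We remove them by a second orbifold, performed jointly with an auxiliary theory built from the moonshine module. The outcome (Th.~\ref{weyl} and Prop.~\ref{allS}) is that the class of automorphism groups is closed under $\Gamma\mapsto\Nor_\Gamma(S)/S$ for finite subgroups $S\subset\Gamma$. The rest is group theory and a lattice construction.

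Several ingredients come from elsewhere. Automorphisms of orbifolds are determined through their action on modules in \cite{Sh}. Nonabelian holomorphic orbifolds with few states of low weight are constructed in \cite{GK}. The way in which orbifolding a normal subgroup produces an anomaly for the quotient is described in \cite{Ta}. Our examples have very large central charge, and we do not prescribe the levels of their currents. They are themselves orbifolds by perfect groups, so we do not decide whether orbifolds by arbitrary finite groups connect all holomorphic nets of a given central charge.

In \S2 we recall what we need about orbifolds and prove a unique factorization lemma. The two orbifold steps are carried out in \S3. In \S4 we apply them, first to finite groups and then to compact Lie groups.

\section{Holomorphic nets and their orbifolds}

We write $\Nor_\Gamma(S)$ and $\Cen_\Gamma(S)$ for normalizers and centralizers. The symmetric and alternating groups of a finite set $X$ are $\Sym(X)$ and $\Alt(X)$.

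\subsection{Nets and vertex operator algebras}

By a VOA we mean a simple unitary vertex operator algebra $V=\bigoplus_{n\ge0}V_n$, with conformal vector $\nu$ and central charge $c(V)=2\|\nu\|^2$. We put $V_{\le h}=\bigoplus_{n\le h}V_n$. Subalgebras, isomorphisms and automorphisms are unitary unless we say otherwise. A subalgebra $A$ has its own conformal vector $\nu_A$, and $c(A)\le c(V)$. The operator $L_0^A$ is nonnegative on $V$, and its kernel is the commutant of $A$. The adjoint of a not necessarily unitary automorphism is again an automorphism. For these facts see \S5 of \cite{CKLW}.

A VOA is \emph{strongly rational} if it is rational and $C_2$-cofinite. It is then generated by some $V_{\le h}$, so its group $\Aut(V)$ of unitary automorphisms is a compact Lie group. We use the following theorem of \cite{OAI}; its last assertion is Th.~6.9 of \cite{CKLW}.

\begin{theorem}\label{nets}
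A strongly rational VOA $V$ generates a completely rational conformal net $\A_V$. All irreducible $V$-modules are unitarizable, and $\Mod(V)$ is a unitary braided category equivalent to the category of finite index representations of $\A_V$. Moreover $\Aut(\A_V)=\Aut(V)$.
\end{theorem}

In particular every irreducible module other than $V$ has strictly positive lowest weight. We call $V\ne\C$ \emph{holomorphic} if it is strongly rational and has no irreducible module except itself. Then $\A_V$ is a holomorphic net with the same automorphism group, so it is enough to construct VOAs.

The examples we start from are the VOAs $V_\Lambda$ of even unimodular lattices and the moonshine module $V^\natural$ (cf.\ \cite{FLM,DGH,DL}). The latter has $c=24$ and $V^\natural_1=0$. Its automorphism group is the Monster $\M$, and $(V^\natural_2)^\M=\C\nu$.

\begin{definition}
$\RR$ is the class of compact Lie groups which are isomorphic to $\Aut(V)$ for some holomorphic VOA $V$.
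\end{definition}

\subsection{The orbifolds}

Let $V$ be holomorphic and let $N\subset\Aut(V)$ be finite. In the next proposition, strong rationality is proved in \cite{Ri}, building on \cite{CM,Mc}. The rest of (1) is in \cite{DLM1,HMT,Ki}, and for (2) and (3) see \cite{DLM2,Ki,Mc,DNR}.

\begin{proposition}\label{orb}
(1) $V^N$ is strongly rational. We have $V=\bigoplus_\pi\pi\otimes V_\pi$, where $\pi$ runs over the irreducible representations of $N$ and the $V_\pi$ are inequivalent irreducible $V^N$-modules, called untwisted. They span a fusion subcategory $\Rep(N)\subset\Mod(V^N)$, in which $V$ is the regular algebra. Every subalgebra between $V^N$ and $V$ is $V^H$ for a unique subgroup $H\subset N$.

(2) For each $g\in N$ there is a unique irreducible $g$-twisted module $V(g)$. The irreducible $V^N$-modules which are not untwisted are those occurring in $V(g)$ with $g\ne1$. They are called twisted.

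(3) The $V(g)$ span a fusion category $\T(V,N)\simeq\Vect_N^\omega$, namely the category of modules over the algebra $V\in\Mod(V^N)$. Its Drinfeld center is $\Mod(V^N)$. These constructions are compatible with subgroups, with tensor products of VOAs, and with the action of the normalizer of $N$. An element $g\in N$ acts on $\T(V,N)$ by conjugation with $V(g)$.
\end{proposition}

The class $\omega$ is the \emph{anomaly} of $N$ on $V$. By Th.~\ref{nets} and \cite{Mu}, $\T(V,N)$ is also the category of $N$-twisted solitons of $\A_V$. Note that $V(g)$ has positive lowest weight when $g\neq1$.

A \emph{trivialization} of $N$ is an isomorphism class of twisted group algebras $\Theta_\psi=\bigoplus_{g\in N}V(g)$ in $\T(V,N)$. Equivalently, it is a $2$-cochain $\psi$ with $\partial\psi=\omega$, taken modulo coboundaries. Trivializations exist if and only if the anomaly vanishes, and then they form a torsor over $H^2(N,\C^\times)$. They classify the module categories of rank one over $\T(V,N)$.

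Indecomposable module categories over a fusion category correspond bijectively to isomorphism classes of Lagrangian algebras in its center (Prop.~4.8 of \cite{DMNO}). By \cite{HKL,CGGH} and Th.~\ref{nets}, a Lagrangian algebra in $\Mod(V^N)$ is a holomorphic VOA containing $V^N$. We denote the one attached to $\psi$ by $V\orb_\psi N$. The modules over a Lagrangian algebra form the dual fusion category, and the invertible ones are the twisted modules for its automorphisms. In our setting this gives the following (cf.\ \cite{DMNO,DS,EG,DNRX}).

\begin{proposition}\label{gauge}
Let $W=V\orb_\psi N$.

(1) $W$ is the direct sum of $V^N$ and of twisted $V^N$-modules. The automorphisms of $W$ which fix $V^N$ pointwise form the group $\Hom(N,\C^\times)$.

(2) Let $E\subset\Aut(V)$ be a finite group containing $N$, and let $G$ be the group of automorphisms of $W$ which fix $V^E$ pointwise. Then $\T(W,G)$ is equivalent to the category spanned by the invertible $\Theta_\psi$-bimodules in $\T(V,E)$.
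\end{proposition}

\subsection{Tensor factors}

A subalgebra $A\subset V$ is a \emph{tensor factor} if $V=A\otimes B$, where $B$ is the commutant of $A$. We call $V\neq\C$ \emph{prime} if its only tensor factors are $\C$ and $V$.

\begin{lemma}\label{factor}
Let $V$ be holomorphic.

(1) A subalgebra $A\ne\C$ is a tensor factor if and only if it is holomorphic.

(2) $V$ has finitely many prime tensor factors. Every tensor factor of $V$ is the tensor product of the prime factors which it contains.
\end{lemma}

\begin{proof}
(1) Let $V=A\otimes B$. The $C_2$-quotient of $V$ is the tensor product of those of $A$ and $B$, so $A$ is $C_2$-cofinite. If $M$ is an admissible $A$-module, then $M\otimes B$ is a sum of copies of $V$. Taking the kernel of $L_0^B$ shows that $M$ is a sum of copies of $A$. Conversely, if $A$ is holomorphic, then $V$ is a sum of copies of $A$, so $V=A\otimes\ker L_0^A$.

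(2) Suppose that $V=A\otimes B=C\otimes D$. We first show that the orthogonal projections of $V_1$ onto $A_1$ and onto $C_1$ commute. Both subspaces are ideals of the reductive Lie algebra $V_1$, so this is clear on the semisimple part. The weights of the center of $V_1$ on $V$ form a Euclidean lattice of full rank (cf.\ \cite{Ma}). Each of the two factorizations splits this lattice into an orthogonal sum. By the Eichler--Kneser theorem \cite{Kn} the two splittings have a common refinement, so the projections commute on the center too.

Write $\nu_A=u+t+v$ with $u\in C_2$, $t\in C_1\otimes D_1$ and $v\in D_2$, and let $o(\cdot)$ denote the weight preserving mode. On $V_1$ the operator $o(\nu_A)=L_0^A$ is the projection onto $A_1$, so it preserves $C_1$. So do $o(u)$ and $o(v)$. But $o(t)$ maps $C_1$ into $D_1$ by contraction with $t$. Hence $t=0$.

Thus $L_0^A=o(u)\otimes1+1\otimes o(v)$ on $C\otimes D$. Restricting to $C$ and to $D$ shows that both terms are nonnegative. Taking kernels gives $B=(B\cap C)\otimes(B\cap D)$. Therefore a prime factor lies either in a given tensor factor or in its commutant. Finally, $V$ is a finite product of primes because every factor other than $\C$ has central charge at least $1/2$. These two facts prove (2).
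\end{proof}

In particular $\Aut(U^{\otimes X})=\Aut(U)\wr\Sym(X)$ if $U$ is prime and holomorphic. If $U$ and $U'$ are nonisomorphic prime holomorphic VOAs, then $\Aut(U\otimes U')=\Aut(U)\times\Aut(U')$.

\section{Orbifolds without extra automorphisms}

\subsection{Lifting automorphisms}

\begin{lemma}\label{lift}
Let $V$ be holomorphic, let $N\subset\Aut(V)$ be a finite perfect group, and let $W=V\orb_\psi N$. Let $D_\psi$ be the stabilizer of $\psi$ in $\Nor_{\Aut(V)}(N)$. Assume that

(a) every automorphism of $W$ preserves $V^N$;

(b) every automorphism of $V^N$ permutes the untwisted modules.

\noindent Then restriction to $V^N$ identifies $\Aut(W)$ with $D_\psi/N$.
\end{lemma}

\begin{proof}
An automorphism $\alpha$ of $V^N$ induces a ribbon autoequivalence of $\Mod(V^N)$. It extends to $V$, or to $W$, exactly when this autoequivalence fixes the isomorphism class of the corresponding algebra. An extension $\tilde\alpha$ is automatically unitary, since $\tilde\alpha^*\tilde\alpha$ is a positive element of the finite automorphism group of that algebra.

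The regular algebra is the only connected \'etale algebra of dimension $|N|$ in $\Rep(N)$. So by (b) every $\alpha$ extends to $V$. The automorphisms of $V$ fixing $V^N$ pointwise are the elements of $N$, and hence
\[
\Aut(V^N)=\Nor_{\Aut(V)}(N)/N.
\]
Different trivializations give nonisomorphic Lagrangian algebras. So the elements which extend to $W$ are those of $D_\psi/N$. The extension is unique by Prop.~\ref{gauge}(1), because $N$ is perfect. By (a) all automorphisms of $W$ arise in this way. The groups are compact and restriction is continuous, so this is an isomorphism of Lie groups.
\end{proof}

\subsection{Diagonal orbifolds of tensor powers}

Let $U$ be holomorphic, let $\Gamma=\Aut(U)$, and let $S\subset\Gamma$ be a finite perfect group, possibly trivial. For a nonempty finite set $X$ we let $\Gamma$ act diagonally on $V=U^{\otimes X}$, and we denote the copy of $U$ at $x\in X$ by $U^{(x)}$.

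\begin{proposition}\label{diag}
There is an integer $k\geq1$, depending only on $U$ and $S$, with the following property. If $k$ divides $|X|$, then $S$ has a trivialization on $V$ which is fixed by $\Nor_\Gamma(S)$. For any such trivialization $\psi$, the VOA $V'=V\orb_\psi S$ satisfies:

(1) $V'_{\le2}=V^S_{\le2}$, and the action of $\Alt(X)$ on $V^S$ extends to a faithful action on $V'$.

\noindent If moreover $P\subset\Alt(X)$ is a nontrivial perfect transitive group in which distinct points have distinct stabilizers, then:

(2) the centralizer of $P$ in $\Aut(V')$ is $\Nor_\Gamma(S)/S$;

(3) $\C$ is the only tensor factor of $V'$ which $P$ fixes pointwise.
\end{proposition}

\begin{proof}
Choose $h\ge2$ such that $U$, $U^S$ and $(U\otimes U)^S$ are generated in weights at most $h$. Choose $\epsilon>0$ such that all weights of $U(g)$, $1\neq g\in S$, are at least $\epsilon$. Put $s=|S|$, and let $k$ be a multiple of $s^2$ with $k\epsilon>h$. Let $m=|X|$ be a multiple of $k$.

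Represent $\T(U,S)$ by a cocycle $\omega$. An element $d\in\Nor_\Gamma(S)$ acts on this category by an automorphism of $S$ together with a $2$-cochain $\beta_d$. For $\T(V,S)$ the corresponding data are $\omega^m$ and $\beta_d^m$. Since $s$ annihilates the cohomology of $S$ in positive degrees, there is a cochain $\psi_0$ with $\partial\psi_0=\omega^s$. Then $d_*(\psi_0\beta_d^s)/\psi_0$ is a $2$-cocycle, so its $s$-th power is a coboundary. Hence $\psi_0^{m/s}$ is a trivialization on $V$ fixed by every $d$.

Now let $\psi$ be any trivialization fixed by $\Nor_\Gamma(S)$. For $g\ne1$ all weights of $V(g)=U(g)^{\otimes X}$ exceed $h$. Thus
\begin{equation}\label{light}
\text{an irreducible $V^S$-module of lowest weight at most $h$ is untwisted,}
\end{equation}
and $V'_{\le h}=V^S_{\le h}$. The subalgebra generated by $V^S_{\le h}$ contains $(U^S)^{\otimes X}$, the fixed point algebra of $S^X$. So it is $V^H$ for a group $H$ between the diagonal $S$ and $S^X$. It also contains $(U^{(x)}\otimes U^{(y)})^S$ for all $x\neq y$, so any two coordinates of an element of $H$ agree. Hence $H=S$, and
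\begin{equation}\label{gen}
V^S\text{ is the subalgebra of $V'$ generated by }V'_{\le h}.
\end{equation}
This gives condition (a) of Lemma~\ref{lift}. The group $S$ acts faithfully on $V_{\le h}$. By (\ref{light}), $\Rep(S)$ is therefore the fusion subcategory generated by the irreducible modules of lowest weight at most $h$. This gives condition (b). So $\Aut(V')=D_\psi/S$.

The group $\Sym(X)$ centralizes $S$. It therefore acts on the torsor of trivializations by translations, through a homomorphism to the abelian group $H^2(S,\C^\times)$. Hence $\Alt(X)\subset D_\psi$. Its action on $V'$ is faithful because it permutes the conformal vectors of the $U^{(x)}$. This proves (1).

For (2), let $d\in D_\psi$ commute with $P$ modulo $S$, and write $d\sigma d^{-1}=s_\sigma\sigma$ for $\sigma\in P$. Both $P$ and $dPd^{-1}$ centralize $S$, so $\sigma\mapsto s_\sigma$ is a homomorphism into the center of $S$. It is trivial because $P$ is perfect. Thus $d$ commutes with $P$. By Lemma~\ref{factor}, $d$ permutes the prime factors of $V$. The prime factors inside $U^{(x)}$ are exactly those whose stabilizer in $P$ is $P_x$. So $d$ preserves each $U^{(x)}$, and by transitivity it is a diagonal element of $\Gamma^X$. Hence $d\in\Nor_\Gamma(S)$. Conversely $\Nor_\Gamma(S)$ lies in $D_\psi$ and commutes with $P$.

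For (3), let $V'=A\otimes B$, where $P$ fixes $A$ pointwise. By (\ref{gen}) we have $V^S=A'\otimes B'$, where $A'$ and $B'$ are generated by $A_{\le h}$ and $B_{\le h}$. In particular $\nu_A,\nu_B\in V^S$. Let $\tilde A$ and $\tilde B$ be the kernels of $L_0^B$ and $L_0^A$ in $V$. They are commuting $S$-invariant subalgebras, and $\tilde A^S=A'$.

We claim that $V=\tilde A\otimes\tilde B$. Let $V_\pi$ have lowest weight at most $h$. By \cite{FHL} it has the form $M\otimes M'$, with $M$ an irreducible $A'$-module and $M'$ an irreducible $B'$-module. The modules $M\otimes B'$ and $A'\otimes M'$ also have lowest weight at most $h$, so they occur in $V$ by (\ref{light}). Thus $M$ occurs in $\tilde A$ and $M'$ occurs in $\tilde B$. So $\tilde A\otimes\tilde B$ contains a copy of $V_\pi$. Being $S$-invariant, it contains all of $\pi\otimes V_\pi$. It therefore contains $V_{\le h}$, which proves the claim.

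The tensor factor $\tilde A$ of $V$ is $P$-invariant. By Lemma~\ref{factor} it equals $C^{\otimes X}$ for an $S$-invariant tensor factor $C$ of $U$. The conformal vectors of the copies of $C$ lie in $\tilde A^S\subset A$, so they are fixed by $P$. But $P$ permutes them transitively. Hence they vanish, and $A=\C$.
\end{proof}

\subsection{Removing the permutations}

\begin{lemma}\label{groupP}
For any integers $k,b\ge1$ there are a finite group $P$ and faithful transitive $P$-sets $X$ and $Y$ such that:

(1) $H_1(P,\Z)=H_2(P,\Z)=0$, all automorphisms of $P$ are inner, and $P$ has no nontrivial abelian normal subgroup;

(2) in each of $X$ and $Y$, distinct points have distinct stabilizers;

(3) $12k$ divides $|X|$ and $|Y|$, and $|Y|>b|X|$;

(4) the restriction maps from $H^3(\Alt(X),\C^\times)$ and $H^3(\Alt(Y),\C^\times)$ to $H^3(P,\C^\times)$ are zero.
\end{lemma}

\begin{proof}
For $d\ge5$ the group $Sp_{2d}(2)$ is simple, with trivial Schur multiplier and no outer automorphism (cf.\ \cite{Atlas}). It acts transitively on the set $X_d$ of nondegenerate $2$-dimensional subspaces of $\F_2^{2d}$, and on the set $Y_d$ of nondegenerate $4$-dimensional subspaces. The stabilizer of such a subspace preserves no other proper nonzero subspace except its orthogonal complement. We have
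\[
|X_d|=4^{d-1}\,\frac{4^d-1}{3},\qquad |Y_d|=4^{2(d-2)}\,\frac{(4^d-1)(4^{d-1}-1)}{45}.
\]
Take $d$ large and such that $4^d-1$ is divisible by the odd part of $45\cdot12k$. Then $12k$ divides $|X_d|$, $|Y_d|$, $|X_{2d}|$ and $|Y_{2d}|$. Put
\[
P=P_1\times P_2=Sp_{2d}(2)\times Sp_{4d}(2),\qquad X=X_d\times X_{2d},\qquad Y=Y_d\times Y_{2d}.
\]
Then (1), (2) and (3) hold.

For (4) it suffices to show that $H_3(P,\Z)\to H_3(\Alt(X),\Z)$ is zero; the argument for $Y$ is the same. By the K\"unneth formula, $H_3$ is additive on products of groups with $H_1=H_2=0$. So we may treat the two factors separately. Let $z\in H_3(P_1,\Z)$. The action of $P_1$ factors through the diagonal map into $P_1^{X_{2d}}$, whose factors act on the blocks $X_d\times\{x\}$. These actions are conjugate in $\Alt(X)$, as $|X_d|$ is even. So the image of $z$ is $|X_{2d}|z'$, where $z'$ is its image under the action on one block.

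The action on one block factors through an embedding $\Sym(X_d)\to\Alt(X)$, obtained by multiplying odd permutations by a fixed transposition outside the block. The third homology of a symmetric group is annihilated by $12$ (cf.\ \cite{Na}). Hence $|X_{2d}|z'=0$. The same argument applies to $P_2$.
\end{proof}

\begin{theorem}\label{weyl}
Let $\Gamma\in\RR$ and let $S\subset\Gamma$ be a finite perfect subgroup. Then there are prime holomorphic VOAs $W$ of arbitrarily large central charge with $\Aut(W)\cong\Nor_\Gamma(S)/S$.
\end{theorem}

\begin{proof}
Let $\Gamma=\Aut(U)$. Choose $k$ which works in Prop.~\ref{diag} both for $(U,S)$ and for $(V^\natural,\M)$. Take $P,X,Y$ from Lemma~\ref{groupP} with $b\ge c(U)$. With trivializations as in Prop.~\ref{diag}, put
\[
V'=U^{\otimes X}\orb S,\qquad V''=(V^\natural)^{\otimes Y}\orb\M .
\]
Then $c(V'')>c(V')$. We write $\nu''$ and $L_0''$ for the conformal vector and the grading operator of $V''$.

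The group $P$ acts on $V'$ through $\Alt(X)$ and on $V''$ through $\Alt(Y)$. Both anomalies vanish by Lemma~\ref{groupP}(4). Since $H^2(P,\C^\times)=0$, the diagonal action on $V=V'\otimes V''$ has a unique trivialization. We define
\[
W=(V'\otimes V'')\orb P .
\]
Its central charge can be made arbitrarily large by replacing $k$ with a multiple.

\emph{Step 1: the weight two space.} The VOA $V''$ contains $((V^\natural)^\M)^{\otimes Y}$ with the same conformal vector, and $P$ acts on this subalgebra by permutations. By \cite{BDM}, an irreducible permutation-twisted module of this subalgebra is a tensor product over the cycles of the permutation. A cycle of length $\ell$ contributes $\lambda/\ell+(\ell-1/\ell)$ to the lowest weight, where $\lambda\ge0$ is the lowest weight of a $(V^\natural)^\M$-module. A nontrivial even permutation has a cycle of length at least $3$, or two cycles of length $2$. So all weights of $V''(\sigma)$, $1\ne\sigma\in P$, are at least $8/3$.

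It follows that $W_2=V^P_2$. By Prop.~\ref{diag}(1), $V''_1=0$ and $V''_2$ is spanned by the conformal vectors of the copies of $V^\natural$. Therefore
\begin{equation}\label{W2}
W_2=V^P_2=(V'_2)^P\oplus\C\nu''.
\end{equation}
Suppose that a vector $e=e'+t\nu''$ of this space is the conformal vector of a subalgebra of $W$ or of $V$. The equation $e_{(1)}e=2e$ gives $t\in\{0,1\}$. If $t=0$, the central charge of $e$ is at most $c(V')$. If $t=1$, it is $c(V'')+2\|e'\|^2$. Hence $\nu''$ is the only such vector with central charge $c(V'')$. Consequently $\nu''$ is fixed by every automorphism of $W$, and by every automorphism of $V$ which normalizes $P$.

\emph{Step 2: the conditions of Lemma~\ref{lift}.} Both $\Mod(V^P)$ and $\Mod((V')^P)$ are equivalent to the center of $\Vect_P$. By \cite{NN}, the Lagrangian subcategories of this center correspond to pairs consisting of an abelian normal subgroup of $P$ and an invariant alternating bicharacter on it. So there is only one, the subcategory of untwisted modules. Thus automorphisms of $V^P$, and of $(V')^P$, permute the untwisted modules. In particular (b) holds.

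Let $\alpha\in\Aut(W)$. By Step 1 it preserves the kernel of $L_0''$ in $W$. This kernel is $(V')^P$, because $L_0''$ is strictly positive on $V(\sigma)=V'(\sigma)\otimes V''(\sigma)$ for $\sigma\ne1$. As a $(V')^P$-module, $V^P$ is a sum of untwisted modules, while its complement in $W$ is a sum of twisted modules. So $\alpha$ preserves $V^P$, and (a) holds.

\emph{Step 3: the automorphism group.} The group $P$ has trivial center and no outer automorphism. By Lemma~\ref{lift},
\[
\Aut(W)\cong\Nor_{\Aut(V)}(P)/P\cong\Cen_{\Aut(V)}(P).
\]
By Step 1 this centralizer fixes $\nu''$, so it preserves $V'$ and $V''$. Prop.~\ref{diag}(2) now gives
\[
\Aut(W)\cong\Cen_{\Aut(V')}(P)\times\Cen_{\Aut(V'')}(P)\cong(\Nor_\Gamma(S)/S)\times(\M/\M).
\]

\emph{Step 4: $W$ is prime.} Let $W=A\otimes B$. By Step 1, one of $\nu_A,\nu_B$ lies in $(V')^P$, say $\nu_A$. Then $\nu''$ lies in the commutant $B$ of $A$, so $A\subset\ker L_0''=(V')^P$. By Lemma~\ref{factor}(1), $A$ is a tensor factor of $V'$. It is fixed pointwise by $P$, so $A=\C$ by Prop.~\ref{diag}(3).
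\end{proof}

\begin{corollary}\label{wreath}
$\RR$ contains the trivial group. If $\Gamma,\Gamma'\in\RR$, then $\Gamma\times\Gamma'\in\RR$, and $\Gamma\wr\Sym(X)\in\RR$ for every nonempty finite set $X$.
\end{corollary}

\begin{proof}
For the first statement take $\Gamma=S=\M$. Taking $S=1$ shows that every group in $\RR$ is realized by prime VOAs of arbitrarily large central charge. Now use the remark after Lemma~\ref{factor}.
\end{proof}

\section{The groups which occur}

\subsection{Arbitrary finite subgroups}

An orbifold by a group $S$ which is not perfect has the extra symmetry $\Hom(S,\C^\times)$. We avoid it by replacing $S$ with perfect subgroups of wreath products.

\begin{proposition}\label{allS}
If $\Gamma\in\RR$ and $S\subset\Gamma$ is any finite subgroup, then $\Nor_\Gamma(S)/S\in\RR$. In particular $\RR$ is closed under quotients by finite normal subgroups.
\end{proposition}

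\begin{proof}
Call a finite group $S$ \emph{removable} if the conclusion holds for every embedding of $S$ in a group of $\RR$. If $S'$ is a characteristic subgroup of $S$, then $\Nor_\Gamma(S)\subset\Nor_\Gamma(S')$, and $\Nor_\Gamma(S)/S'$ is the normalizer of $S/S'$ in $\Nor_\Gamma(S')/S'$. So $S$ is removable if $S'$ and $S/S'$ are. A minimal nontrivial characteristic subgroup is perfect or elementary abelian, and perfect groups are removable by Th.~\ref{weyl}. It remains to treat an elementary abelian $p$-group $A\subset\Gamma$, and we use induction on the prime $p$.

Let $X=\F_p^3$ and $J=X\rtimes SL_3(p)\subset\Sym(X)$. Let $B\subset A^X$ be the group of affine maps $X\to A$, and put
\[
N=B\rtimes J\subset\Gamma\wr\Sym(X).
\]
The group $J$ is perfect. Constant maps are differences of translates of linear maps, and $SL_3(p)$ has no coinvariants on $B/A$. So $[B,J]=B$, and $N$ is perfect.

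We compute its normalizer. The normalizer of $J$ in $\Sym(X)$ is $X\rtimes GL_3(p)$, because the translations form the unique minimal normal subgroup of $J$. This group normalizes $N$. So it is enough to find the elements $\gamma=(\gamma_x)\in\Gamma^X$ which normalize $N$. For $\sigma\in J$ the commutator $[\gamma,\sigma]$ lies in $N\cap\Gamma^X=B$. Hence $\gamma_x=a(x)\gamma_0$ for a function $a:X\to A$ such that, in additive notation, $a\circ\sigma-a$ is affine for all $\sigma\in J$. Using translations we see that
\[
a(x+y+z)-a(x+z)-a(y+z)+a(z)
\]
is independent of $z$ and bilinear in $x,y$. Using $SL_3(p)$ we see that this bilinear map is invariant. It is therefore zero, since $X$ is not isomorphic to its dual. So $a\in B$. Finally, $\gamma_0$ normalizes $B$ if and only if it normalizes $A$.

The normalizer of $N$ modulo $N$ is thus $(\Nor_\Gamma(A)/A)\times\F_p^\times$. This group lies in $\RR$ by Cor.~\ref{wreath} and Th.~\ref{weyl}. All primes dividing $p-1$ are smaller than $p$, so $\F_p^\times$ is removable by induction. Hence $\Nor_\Gamma(A)/A\in\RR$.
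\end{proof}

\subsection{Finite groups and their twisted solitons}

\begin{lemma}\label{finite}
Every finite group $G$ lies in $\RR$.
\end{lemma}

\begin{proof}
By Frucht's theorem \cite{Fr}, $G$ is the automorphism group of a finite simple graph, with vertex set $I$. Let $Z_i$, $i\in I$, be copies of a set with three elements. The group $S=\prod_i\Sym(Z_i)$ acts on
\[
Z=\coprod_{i\in I}Z_i\ \amalg\coprod_{\{i,j\}\text{ an edge}}Z_i\times Z_j ,
\]
and $G$ acts on $Z$ normalizing $S$.

A permutation $\tau$ which normalizes $S$ permutes the orbits $Z_i$, and it permutes the factors of $S$ in the same way. It also permutes the orbits of size nine, so it induces an automorphism of the graph. After multiplication by an element of $S\rtimes G$ we may assume that $\tau$ fixes $\coprod_iZ_i$ pointwise. Then $\tau$ centralizes $S$. Distinct points of $Z$ have distinct stabilizers in $S$, so $\tau=1$. Hence $\Nor_{\Sym(Z)}(S)/S\cong G$. Since $\Sym(Z)\in\RR$ by Cor.~\ref{wreath}, Prop.~\ref{allS} applies.
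\end{proof}

\begin{theorem}\label{anomaly}
Let $G$ be a finite group and $\omega\in H^3(G,\C^\times)$. There is a holomorphic VOA $W$ with $\Aut(W)=\Aut(\A_W)\cong G$ and $\T(W,G)\simeq\Vect_G^\omega$.
\end{theorem}

\begin{proof}
We may assume that $n=|G|>1$. Let $\mu\subset\C^\times$ be the group of $n$-th roots of unity. The class $\omega$ comes from $H^3(G,\mu)$. Let $\tilde A$ be the $G$-module of all functions $G\to\mu$, and let $A=\tilde A/\mu$ be its quotient by the constants. The connecting map $H^2(G,A)\to H^3(G,\mu)$ is an isomorphism. So there is an extension $E_0$ of $G$ by $A$, with a section $e_g$ and $e_ge_h=a_{g,h}e_{gh}$, such that for lifts $\tilde a_{g,h}\in\tilde A$ the cocycle
\begin{equation}\label{cocycle}
(g,h,l)\longmapsto g(\tilde a_{h,l})\,\tilde a_{g,hl}\,\tilde a_{gh,l}^{-1}\,\tilde a_{g,h}^{-1}\in\mu
\end{equation}
represents $\omega$.

Choose a prime $q>3$ with $q\equiv1\bmod n$. Let $\tilde S$ be the product of copies of $SL_n(q)$ indexed by $G$, with $G$ permuting the factors. It is perfect, and we identify its center with $\tilde A$. Put
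\[
S=\tilde S/\mu,\qquad E=(S\rtimes E_0)/\{(a,a^{-1}):a\in A\}.
\]
Then $S$ is a perfect normal subgroup of $E$ with quotient $G$. The conjugation action of $E$ on $S$ lifts to an action on $\tilde S$ which fixes $\mu$.

By Lemma~\ref{finite}, $E=\Aut(U)$ for a holomorphic $U$. We run the proof of Th.~\ref{weyl} for $(U,S)$, with $k$ divisible by $|E|$. Then $E$ has no anomaly on $U^{\otimes X}$, and we identify $\T(U^{\otimes X},E)$ with $\Vect_E$. The algebra
\[
\Theta=\C[\tilde S]\otimes_{\C[\mu]}\C\in\Vect_E
\]
is a twisted group algebra of $S$. Since $E$ acts on it, the corresponding trivialization is fixed by $E$. We use this trivialization to define $V'$.

For $e\in E$ let $\delta_e$ be the simple object of $\Vect_E$ of degree $e$. Make $\Theta_e=\Theta\otimes\delta_e$ a $\Theta$-bimodule by $(r\otimes\delta_e)r'=r\,e(r')\otimes\delta_e$. Then $\Theta_e\otimes_\Theta\Theta_f=\Theta_{ef}$, associatively. An invertible bimodule is supported on a coset $Se$ and differs from $\Theta_e$ by a character of $S$. As $S$ is perfect, the $\Theta_{e_g}$, $g\in G$, represent all invertible bimodules.

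Multiplication by $\tilde a_{g,h}$ is a bimodule isomorphism $\Theta_{e_ge_h}\to\Theta_{e_{gh}}$. With these isomorphisms the associator is (\ref{cocycle}), or its inverse according to conventions; in the second case we start from $\omega^{-1}$. By Prop.~\ref{gauge}(2), the group $E/S$ acts on $V'$ with $\T(V',E/S)\simeq\Vect_G^\omega$.

Finally $G\times P$ acts on $V'\otimes V''$. By Lemma~\ref{groupP}(1) and the K\"unneth formula, its anomaly is determined by the restrictions to $G$ and to $P$. So
\[
\T(V'\otimes V'',G\times P)\simeq\Vect_G^\omega\boxtimes\Vect_P .
\]
The bimodules over $\C[P]$ form $\Vect_G^\omega\boxtimes\Rep(P)$, and the invertible ones span $\Vect_G^\omega$. We have $\Aut(W)\cong E/S$ by Th.~\ref{weyl}, and a second use of Prop.~\ref{gauge}(2) finishes the proof.
\end{proof}

\begin{corollary}\label{isolated}
There are prime holomorphic VOAs $W$ of arbitrarily large central charge with $\Aut(W)=\Aut(\A_W)=1$. Such a $W$ is not isomorphic to $V\orb_\psi N$ for any holomorphic $V$ and any nontrivial solvable group $N$. In particular no chain of cyclic or solvable orbifold constructions connects $W$ to a lattice VOA.
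\end{corollary}

\begin{proof}
Apply Th.~\ref{weyl} with $\Gamma=S=\M$. By Prop.~\ref{gauge}(1), the automorphism group of $V\orb_\psi N$ contains $\Hom(N,\C^\times)$, which is nontrivial if $N\neq1$ is solvable.
\end{proof}

\subsection{Tori and outer automorphisms}

To treat a disconnected compact group we must control the action of its components on the identity component. The next lemma does this.

\begin{lemma}\label{semidirect}
Let $\Gamma\in\RR$, let $S\subset\Gamma$ be finite, and let $f:E\to\Nor_\Gamma(S)$ be a homomorphism from a finite group. Then $\Cen_\Gamma(S)\rtimes E\in\RR$.
\end{lemma}

\begin{proof}
The group $\Gamma\times(S\rtimes E)$ is in $\RR$ by Lemma~\ref{finite} and Cor.~\ref{wreath}. The normalizer of the diagonal copy of $S$ consists of the pairs $(\gamma sf(e),se)$ with $\gamma\in\Cen_\Gamma(S)$, $s\in S$ and $e\in E$. Its quotient by the diagonal is $\Cen_\Gamma(S)\rtimes E$. Now use Prop.~\ref{allS}.
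\end{proof}

\begin{definition}
Let a finite group $F$ act on a compact connected Lie group $H$. The pair $(H,F)$ is \emph{accessible} if there are $\Gamma,S,E$ as in Lemma~\ref{semidirect}, a surjection $E\to F$, and an $E$-equivariant surjective homomorphism $\Cen_\Gamma(S)\to H$ with finite kernel.
\end{definition}

\begin{lemma}\label{access}
Let $(H,F)$ and $(H',F')$ be accessible. Then $H\rtimes F\in\RR$. The pairs $(H\times H',F\times F')$ and $(H^X,F\wr\Sym(X))$ are accessible, and so is $(H,F_1)$ for every homomorphism $F_1\to F$ from a finite group.
\end{lemma}

\begin{proof}
The group $H\rtimes F$ is the quotient of $\Cen_\Gamma(S)\rtimes E$ by a finite normal subgroup, so it lies in $\RR$. For products take products of the data, and for $F_1$ replace $E$ by $E\times_FF_1$. For the wreath product we may assume $S\ne1$, after multiplying $\Gamma$ and $S$ by $\Z/2$. Then the centralizer of $S^X$ in $\Gamma\wr\Sym(X)$ is $\Cen_\Gamma(S)^X$, and we use $E\wr\Sym(X)$.
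\end{proof}

Our accessible pairs come from the following lattices. All lattices are positive definite, and a root is a vector of norm $2$.

\begin{lemma}\label{lattice}
Let $L\neq0$ be an even lattice. There are a lattice $R$ with an orthonormal basis $r_1,\dots,r_m$, a finite group $J\subset O(R)$ with $R^J=\Z r_1$, and an even unimodular lattice $\Lambda$ with $L\otimes R\subset\Lambda\subset L^*\otimes R$, such that:

(1) $\Lambda$ is invariant under $O(L)\times J$, and all its roots lie in $L\otimes R$;

(2) the map $L^*/L\to(L^*\otimes R)/\Lambda$, $x\mapsto x\otimes r_1$, is injective, and its image has an $O(L)$-invariant complement. In particular $L\otimes r_1$ is primitive in $\Lambda$.
\end{lemma}

\begin{proof}
Choose $n\geq2$ such that $nL^*\subset L$, and such that $n(x,x)$ is an even integer larger than $4$ for all nonzero $x\in L^*$. Let $R$ and $R'$ be the even and odd parts of the exterior algebra of $\Z^n$, with the monomials $e_I$, $I\subset\{1,\dots,n\}$, as orthonormal bases. Put $m=2^{n-1}$ and $r_1=e_\emptyset$. Let $J$ be the group induced by the permutations of $e_1,\dots,e_n$. A monomial of degree at least $2$ is negated by a transposition, so $R^J=\Z r_1$.

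Let $\kappa$ be the sum of exterior multiplication and contraction with $e_1+\dots+e_n$. It is self-adjoint, it commutes with the permutations, and $\kappa^2=n$. So $C=\kappa R'$ has an orthogonal basis of vectors of norm $n$. It has index $n^{m/2}$ in $R$, and it contains $nR$. If $|I|$ is odd and $1\notin I$, then $\kappa e_I-e_1\wedge e_I$ does not involve $e_1$. Hence the $m/2$ even monomials without $e_1$ generate $R/C$. By comparing orders, they form a basis of $R/C$ over $\Z/n$. This basis includes $r_1$.

Put $\Lambda=L\otimes R+L^*\otimes C$. This lattice is even by the choice of $n$, and it is invariant under $O(L)\times J$. With $A=L^*/L$ we have
\[
(L^*\otimes R)/\Lambda=A\otimes(R/C)\cong A^{m/2}.
\]
This proves (2). It also gives $[\Lambda:L\otimes R]=|A|^{m/2}$, so $\Lambda$ is unimodular.

Let $v\in\Lambda$ have nonzero image $a=\sum_Ia_I\otimes e_I$ in $A\otimes R$. Then $\kappa a=0$. Choose $I$ with $a_I\ne0$. For each $i$, the coefficient of $\kappa a$ at the symmetric difference $I\triangle\{i\}$ vanishes. So there is $j\ne i$ with $a_{I\triangle\{i,j\}}\ne0$. Thus $a$ has more than $n/2$ nonzero coefficients. Each contributes more than $4/n$ to $(v,v)$, so $v$ is not a root.
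\end{proof}

Let $\Gamma=\Aut(V_\Lambda)$. We recall some facts from \cite{FLM,DN,DL}. The group $\Gamma$ contains the torus
\[
T_\Lambda=\Hom(\Lambda,U(1))=(\Lambda\otimes\R)/\Lambda .
\]
It also contains a finite group $O(\hat\Lambda)$ normalizing $T_\Lambda$, which is an extension of $O(\Lambda)$ by $\Hom(\Lambda,\pm1)$. This group permutes the vectors $\pm e^\lambda$, $\lambda\in\Lambda$. The weight one space of $V_\Lambda$ is spanned by $\Lambda\otimes\C$ and the $e^\alpha$ with $\alpha$ a root. An automorphism which preserves $\Lambda\otimes\C$ induces an isometry of $\Lambda$, and it lies in $T_\Lambda$ if that isometry is trivial.

We write $T[3]$ for the $3$-torsion of a torus $T$. By Minkowski's lemma, an automorphism of $T$ of finite order which is trivial on $T[3]$ is trivial.

\begin{proposition}\label{torus}
$(T,F)$ is accessible for every action of a finite group $F$ on a torus $T$.
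\end{proposition}

\begin{proof}
We may assume $T\ne1$. Write $T=(L\otimes\R)/L$, and give $L$ an $F$-invariant even form without roots. Take $\Lambda$ from Lemma~\ref{lattice}. It has no roots, so $\Gamma=T_\Lambda\,O(\hat\Lambda)$. Let $S$ be generated by $T_\Lambda[3]$ and the preimage of $J$ in $O(\hat\Lambda)$. The group $E=F\times_{O(\Lambda)}O(\hat\Lambda)$ normalizes $S$.

By Minkowski's lemma $\Cen_\Gamma(S)\subset T_\Lambda$, so $\Cen_\Gamma(S)=(T_\Lambda)^J$. The identity component of this abelian group is the torus of the primitive sublattice $L\otimes r_1$, which is $T$. If $j$ is the number of components, then $t\mapsto t^j$ is the required surjection onto $T$.
\end{proof}

For a simply connected semisimple compact group $H$ we fix a pinning, that is, a maximal torus, simple roots and simple root vectors. We identify $\Out(H)$ with the group of automorphisms which preserve the pinning.

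\begin{proposition}\label{simple}
$(H,\Out(H))$ is accessible for every simply connected simple compact Lie group $H$.
\end{proposition}

\begin{proof}
First let $H$ be simply laced, with root lattice $L$, and take $\Lambda$ from Lemma~\ref{lattice}. We identify $L$ with $L\otimes r_1$. The identity component $\Gamma^0$ is a quotient of $H^m$, with maximal torus $T_\Lambda$ and center $Z(\Gamma^0)=(L^*\otimes R)/\Lambda$. By Lemma~\ref{lattice}(2) the first copy of $H$ embeds in $\Gamma^0$, and
\begin{equation}\label{split}
H\cdot Z(\Gamma^0)=H\times Z
\end{equation}
for a finite group $Z$ which is invariant under $O(L)$. We pin $H$ by the vectors $e^\alpha$ of the simple roots. Let $T'\subset T_\Lambda$ be the subtorus orthogonal to $L$.

Let $S$ be the centralizer of $H$ in the finite group $T_\Lambda[3]\,O(\hat\Lambda)$. Let $E$ consist of the elements of $O(\hat\Lambda)$ which lie over $\sigma\otimes1$ for a diagram automorphism $\sigma$ and which preserve the pinning of $H$. Then $E$ normalizes $S$. Since $L$ is primitive, every sign character of $L$ extends to $\Lambda$. So the signs with which a lift of an isometry acts on the simple root vectors of $H$ can be changed at will. It follows that $E\to\Out(H)$ is onto. It also follows that $S$ contains a lift of the reflection $s_\alpha$ for every root $\alpha$ orthogonal to $L$.

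We claim that $H\subset\Cen_\Gamma(S)\subset H\cdot Z(\Gamma^0)$. The first inclusion holds by definition. The group $S$ contains $T'[3]$, whose fixed space in $\Lie(\Gamma)$ is $\Lie(H)\oplus\Lie(T')$. Because of the reflections, the fixed space of $S$ is $\Lie(H)$. So an element $\gamma\in\Cen_\Gamma(S)$ normalizes $H$ and $T'$. It centralizes $T'$ by Minkowski's lemma. After multiplying by an element of $H$, we may assume that it acts on $H$ by some $\sigma\in\Out(H)$.

Then $\gamma$ induces the isometry of $\Lambda$ which is $\sigma$ on $L$ and the identity on $L^\perp$. As $L$ is primitive and $\Lambda$ is unimodular, $\Lambda$ projects onto $L^*$. Hence $(\sigma-1)L^*\subset L$. Diagram automorphisms act faithfully on $L^*/L$, so $\sigma=1$. Thus $\gamma\in T_\Lambda$ is a character of $\Lambda$ which is trivial on $L$. For a root $\alpha$ orthogonal to $L$, choose $x\in\Lambda$ with $(x,\alpha)=1$. Since $\gamma$ is invariant under $s_\alpha$, we get $\gamma(\alpha)=\gamma(x-s_\alpha x)=1$. So $\gamma\in Z(\Gamma^0)$, and the claim is proved.

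The projection onto $H$ in (\ref{split}) is now an $E$-equivariant surjection $\Cen_\Gamma(S)\to H$ with finite kernel. This settles the simply laced case.

The remaining groups are $Sp(n)$, $Spin(2n+1)$, $F_4$ and $G_2$, and they have no outer automorphisms. Each is the fixed point group of a cyclic subgroup $O\subset\Out(H')$, where $H'$ is $SU(2n)$, $Spin(2n+2)$, $E_6$ and $Spin(8)$ respectively. By the first part and Lemma~\ref{access}, $H'\rtimes O\in\RR$. The centralizer of $O$ in this group is $H\times O$, so $(H,1)$ is accessible.
\end{proof}

\subsection{Compact Lie groups}

\begin{theorem}\label{main}
Let $K$ be any compact Lie group. There are prime holomorphic VOAs $W$, of arbitrarily large central charge, such that
\[
\Aut(W)=\Aut(\A_W)\cong K .
\]
In particular $K$ is the full automorphism group of a holomorphic conformal net.
\end{theorem}

\begin{proof}
Let $T$ be the identity component of the center of $K^0$, and let $H$ be the simply connected cover of the commutator subgroup of $K^0$. The map $T\times H\to K^0$ is a finite covering, and $K$ acts on $T\times H$ by conjugation. Write $H=\prod_iH_i^{X_i}$ with pairwise nonisomorphic simple groups $H_i$, and fix a pinning.

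The stabilizer $K'$ of the pinning in $K$ meets every component of $K$, and its identity component is $T$. There is a finite subgroup $F\subset K'$ which meets every component of $K'$ (cf.\ Lemme~5.11 of \cite{BS}). So multiplication gives a surjection
\[
(T\times H)\rtimes F\longrightarrow K
\]
with finite kernel. The group $F$ acts on $H$ through $\prod_i\Out(H_i)\wr\Sym(X_i)$. By Prop.~\ref{torus}, Prop.~\ref{simple} and Lemma~\ref{access}, the pair $(T\times H,F)$ is accessible. Hence $(T\times H)\rtimes F\in\RR$, and $K\in\RR$ by Prop.~\ref{allS}. Now apply Th.~\ref{weyl} with $S=1$, and Th.~\ref{nets}.
\end{proof}

\begin{corollary}\label{reductive}
A complex algebraic group is the group of all automorphisms, unitary or not, of a unitary holomorphic vertex operator algebra if and only if it is reductive. Here reductive groups need not be connected.
\end{corollary}

\begin{proof}
Let $V$ be holomorphic and generated by $V_{\le h}$. The group of all automorphisms of $V$ is an algebraic subgroup of $GL(V_{\le h})$ by \cite{DG}, and it is closed under adjoints. So it is reductive, and it is the complexification of its unitary part $\Aut(V)$. Conversely every complex reductive group is the complexification of a compact Lie group, and Th.~\ref{main} applies.
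\end{proof}

\end{document}
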